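\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\newtheorem*{repscheme}{Theorem \ref{thm:scheme}}
\newtheorem*{repfragile}{Theorem \ref{thm:fragile}}

\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}

\title{Maximum Weight Independent Set when excluding an induced minor:\\
an approximation scheme for $K_{t,t}$ and constellations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dallard, Milanič, and Štorgel asked whether excluding a planar induced minor makes \textsc{Max Weight Independent Set} polynomial-time solvable. Bonnet and Chang recently gave a negative answer. They also showed that every class excluding an induced minor admits a quasipolynomial-time approximation scheme. It remains to understand which of these classes admit a polynomial-time scheme, as all proper minor-closed classes do.

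We give, for every $t$, a randomized approximation scheme running in time $n^{O_t(\eps^{-10})}$ in graphs excluding $K_{t,t}$ as an induced minor. It follows from a structural theorem: one can delete a random set, containing each vertex with probability at most $\eps$, so that the remaining graph has tree-independence number $O_t(\eps^{-10})$. Consequently, an induced-minor-closed class has such a Baker-type property if and only if it misses some complete bipartite graph. The algorithm works more generally in graphs that exclude any fixed induced minor and have no large constellation. These include minor-free graphs, even-hole-free graphs, and unit disk graphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

In \textsc{Max Weight Independent Set} (MWIS), we are given a graph with non-negative vertex weights, and we seek a heaviest set of pairwise non-adjacent vertices. Even with unit weights, the problem is NP-hard to approximate within $n^{1-\eps}$~\cite{Zuckerman}. One therefore studies inputs that avoid a fixed pattern $H$.

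When $H$ is excluded as a \emph{minor}, the situation is well understood. If $H$ is planar, treewidth is bounded and MWIS is solvable in polynomial time. Otherwise the problem is NP-hard, but it has a polynomial-time approximation scheme (PTAS). The reason is Baker's layering technique~\cite{Baker}, extended to all proper minor-closed classes by DeVos et al.~\cite{DeVos}. For every $\eps>0$ there is a random set $X$, containing each vertex with probability at most $\eps$, such that $G-X$ has bounded treewidth. Dvořák~\cite{Dvorak16} calls this property \emph{fractional treewidth-fragility}.

One would like a parallel theory for \emph{induced minors}, which would also cover dense graphs. Dallard, Milanič, and Štorgel~\cite{DMS3} asked whether MWIS is solvable in polynomial time whenever a planar graph is excluded as an induced minor. Bonnet, Duron, Geniet, Thomassé, and Wesolek~\cite{BDGTW} gave a polynomial-time algorithm for $H=K_1+tK_2$ and a quasipolynomial-time algorithm for $H=tC_3\uplus C_4$, both for unit weights. However, Bonnet and Chang~\cite{BC1} proved NP-hardness when $H$ is the $5\times5$ grid, and hardness persists for some $16$-vertex trees~\cite{CMPR}. Approximation fares better. For every $H$, Bonnet and Chang~\cite{BC2} obtained a quasipolynomial-time approximation scheme (QPTAS), using the separator theorem of Korhonen and Lokshtanov~\cite{KL}. This leads to the following question.

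\begin{question}\label{q:ptas}
Which classes excluding an induced minor admit a PTAS for MWIS?
\end{question}

These classes may contain all cliques, so treewidth must be replaced by the \emph{tree-independence number}, which measures a bag by its independence number instead of its size~\cite{Yolov,DMS2}. Following Galby, Munaro, and Yang~\cite{GMY}, a class is \emph{fractionally tree-$\alpha$-fragile} if it has the above deletion property with this parameter in place of treewidth. They established the property for intersection graphs of fat objects, and used it to derive approximation schemes. The structural counterpart of Question~\ref{q:ptas} is then:

\begin{question}\label{q:fragile}
Which induced-minor-closed classes are fractionally tree-$\alpha$-fragile?
\end{question}

Without deletions, the growth of the tree-independence number in such classes was classified by Chudnovsky, Codsi, E~S, and Lokshtanov~\cite{CCEL}. It is linear if the class contains every $K_{t,t}$. Otherwise it is $\tilde\Theta(\sqrt n)$ if the class contains every wall, and $n^{o(1)}$ if it does not. The last case includes even-hole-free graphs, for which an exact quasipolynomial-time algorithm is known~\cite{CGHLS}. Even there, we are not aware of a PTAS for MWIS. For unit weights, local search~\cite{CH,HQ} does give a PTAS as soon as $K_{t,t}$ is excluded as an induced minor, since two independent sets then induce a sparse graph with small separators. That argument does not handle weights. Table~\ref{tbl} summarizes the situation.

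\begin{table}[ht]
\centering
\begin{tabular}{lccc}
\toprule
class & exact & scheme, before & scheme, now\\
\midrule
$H$-minor-free & NP-hard & PTAS & PTAS\\
even-hole-free & quasipolynomial & QPTAS & \fbox{PTAS}\\
no $K_{t,t}$, no wall as induced minor & $2^{n^{o(1)}}$ & QPTAS & \fbox{PTAS}\\
$K_{t,t}$-induced-minor-free & NP-hard & QPTAS & \fbox{PTAS}\\
$H$-induced-minor-free & NP-hard & QPTAS & QPTAS\\
\bottomrule
\end{tabular}
\caption{MWIS in some classes. Hardness entries refer to suitable fixed $H$ and $t$. The framed schemes are new, and are randomized.}
\label{tbl}
\end{table}

\medskip
\noindent\textbf{Our results.}
We answer Question~\ref{q:fragile} completely. We answer Question~\ref{q:ptas} positively for every induced-minor-closed class that misses some complete bipartite graph.

\begin{theorem}\label{thm:scheme}
For every $t$, there is a randomized algorithm that, given $\eps\in(0,1)$ and a weighted $n$-vertex $K_{t,t}$-induced-minor-free graph, returns with probability at least $1/2$ an independent set of weight at least $1-\eps$ times the optimum, in expected time $n^{O_t(\eps^{-10})}$.
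\end{theorem}

An exact algorithm is not to be expected, as planar graphs exclude $K_{3,3}$. We actually need to exclude only very special models of $K_{t,t}$. Following Chudnovsky, Hajebi, and Spirkl~\cite{CHS}, an \emph{$s$-constellation} consists of an independent set $A$ of size $s$ and $s$ pairwise anticomplete induced paths in $G-A$, such that every vertex of $A$ has a neighbor on every path. Let $\G(H,s)$ be the class of $H$-induced-minor-free graphs with no $s$-constellation.

\begin{theorem}\label{thm:fragile}
For every graph $H$ and positive integer $s$, there is a randomized algorithm that, given $\eps\in(0,1)$ and an $n$-vertex graph $G\in\G(H,s)$, outputs a set $X\subseteq V(G)$ and a tree-decomposition of $G-X$ with independence number $O_{H,s}(\eps^{-10})$, such that $\Pr[v\in X]\le\eps$ for every vertex $v$. Its expected running time is $n^{O_{H,s}(\eps^{-10})}$.
\end{theorem}

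The class $\G(K_{t,t},t)$ is the class of $K_{t,t}$-induced-minor-free graphs. Moreover, $\G(H,s)$ contains all $H$-induced-minor-free graphs with no induced $K_{1,s}$, and so it contains unit disk graphs for suitable $H$ and $s$. Theorem~\ref{thm:fragile} has the following consequences.

\begin{corollary}\label{cor:dichotomy}
An induced-minor-closed class is fractionally tree-$\alpha$-fragile if and only if it does not contain every complete bipartite graph.
\end{corollary}

\begin{corollary}\label{cor:meta}
Let $\Pi$ be a hereditary $\mathrm{CMSO}_2$-definable class of bounded clique number, such as forests, planar graphs, or $q$-colorable graphs. Finding a heaviest induced subgraph in $\Pi$ admits a randomized PTAS on $\G(H,s)$.
\end{corollary}

We do not use layerings. Recursive separators are the natural alternative, but they expose each vertex to deletion about $\log n$ times. This forces bags of polylogarithmic independence number, and so gives only quasipolynomial time. Two ingredients remove this loss.

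The first is a random balanced separator whose risk is very unevenly spread: the vertices that it contains with probability at least $\lambda$ have independence number $O(\lambda^{-9})$, for all $\lambda$ simultaneously. By duality, this amounts to showing that two random paths from a sufficiently spread-out flow rarely touch. We prove this by induction on the congestion of the vertices. Constellations are the only obstacle to the induction.

The second is an amortization. Every vertex carries a clock that decreases at each level of the recursion, and its risk is exponentially small in the value of its clock. When the clock runs out, the vertex enters the bags and can no longer be deleted. The total risk of a vertex is thus a geometric series. We balance each separator with respect to the clocks, which keeps the independence number of the bags bounded.

Several steps follow earlier work. Extracting an induced minor from a flow is due to Korhonen and Lokshtanov~\cite{KL}. The rounding is the random partition of Calinescu, Karloff, and Rabani~\cite{CKR}, analyzed as in~\cite{MN}, with priorities in the spirit of~\cite{EFN}. Exempting a few vertices from deletion appears in Dvořák's work on weighted separators~\cite{Dvorak22}. Balancing with respect to a large independent set comes from~\cite{DFGKM}.

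\medskip
Section~\ref{sec:prelim} collects definitions and two simple lemmas. Section~\ref{sec:sep} constructs the random separators, and Section~\ref{sec:scheme} proves the theorems and corollaries.

\section{Preliminaries}\label{sec:prelim}

For $U\subseteq V(G)$, we write $\alpha(U)$ for the independence number of $G[U]$, and $N(U)$ and $N[U]$ for the open and closed neighborhoods of $U$. Two vertex sets \emph{touch} if they intersect or are joined by an edge, and are \emph{anticomplete} otherwise. We identify a path with its vertex set. A single vertex counts as a path. For a function $\ell$ on the vertices, $\{\ell\ge\lambda\}$ denotes the set of vertices $v$ with $\ell_v\ge\lambda$.

A graph $H$ is an \emph{induced minor} of $G$ if there are disjoint connected sets $B_a\subseteq V(G)$, for $a\in V(H)$, such that distinct sets $B_a,B_b$ touch exactly when $ab\in E(H)$. A \emph{tree-decomposition} assigns vertex sets, called \emph{bags}, to the nodes of a tree, so that every edge lies in a bag and the bags containing any given vertex form a non-empty subtree. Its \emph{independence number} is the largest $\alpha(B)$ over its bags $B$. The \emph{tree-independence number} of a graph is the minimum over its tree-decompositions. Given a tree-decomposition of polynomial size with independence number $k\ge1$, MWIS can be solved in time $n^{O(k)}$~\cite{Yolov,DMS2}.

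From now on, we fix $H$ and $s$, and write $\G=\G(H,s)$. This class is hereditary. All constants, including those hidden in $O(\cdot)$, may depend on $H$ and $s$, but never on $\eps$. Adding a universal vertex to $H$ only enlarges $\G$, so we assume that $H$ has an edge and no isolated vertex.

Dvořák~\cite{Dvorak18} proved that graphs with no $K_{s,s}$ subgraph and no induced subdivision of $H$ have bounded expansion. Classes of bounded expansion have linear neighborhood complexity~\cite{Gajarsky}. We use these results in the following form.

\begin{theorem}[\cite{Dvorak18,Gajarsky}]\label{thm:sparse}
There is a positive integer $d$ such that every graph $F$ with no $K_{s,s}$ subgraph and no induced subdivision of $H$ has at most $d|V(F)|$ edges. Moreover, for every $A\subseteq V(F)$, the vertices outside $A$ have at most $d|A|$ distinct non-empty neighborhoods in $A$.
\end{theorem}

Given an independent set $A$, an induced path $Q$ of $G-A$ is \emph{rich} if $|N(Q)\cap A|>2d$.

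\begin{lemma}\label{lem:rich}
Let $A$ be an independent set of $G\in\G$, and let $Q_1,\dots,Q_r$ be pairwise anticomplete rich paths. Then $\sum_i|N(Q_i)\cap A|\le 2d|A|$.
\end{lemma}
\begin{proof}
Let $e$ be this sum. In $G[A\cup Q_1\cup\dots\cup Q_r]$, contract each $Q_i$ to a vertex. We obtain a bipartite induced minor of $G$ with $e$ edges. It has no induced subdivision of $H$. It has no $K_{s,s}$ subgraph either, as this would yield an $s$-constellation in $G$. Hence $e\le d|A|+dr\le d|A|+e/2$.
\end{proof}

We will need a constant-factor approximation for unit weights, which local search provides.

\begin{lemma}\label{lem:local}
Let $c_0=2d^2+2$. Given $G\in\G$, one can find in polynomial time an independent set of size at least $\alpha(G)/c_0$.
\end{lemma}
\begin{proof}
Compute an independent set $J$ that cannot be enlarged by removing $i\le2d$ vertices and adding $i+1$. Let $I$ be a maximum independent set, $A=J\setminus I$, and $B=I\setminus J$. Every vertex of $B$ has a neighbor in $J$, and all such neighbors lie in $A$. By Lemma~\ref{lem:rich}, at most $|A|$ vertices of $B$ are rich.

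The bipartite graph $G[A\cup B]$ has no $K_{s,s}$. By Theorem~\ref{thm:sparse}, the other vertices of $B$ thus have at most $d|A|$ distinct neighborhoods in $A$. By the choice of $J$, each of these is shared by at most $2d$ vertices. So $|I|\le|J|+|B|\le c_0|J|$.
\end{proof}

\section{Random separators in graphs with no large constellation}\label{sec:sep}

We first show that two random paths rarely touch, provided that their congestion is small compared with some random independent set. We state the condition this way, rather than vertex by vertex, in order to allow large cliques.

\begin{lemma}\label{lem:touch}
For every $\delta>0$ there is $\kappa>0$ such that the following holds for every $G\in\G$. Let $P$ be a random induced path of $G$, possibly empty, and let $I$ be a random independent set. Suppose that $\Pr[v\in P]=w_v\Pr[v\in I]$ for every vertex $v$, where $w_v\ge0$, and that
\[\E\sum_{v\in I}w_v^{8/7}\le\kappa.\]
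Then two independent copies $P,P'$ of the path touch with probability at most $\delta$.
\end{lemma}
\begin{proof}
We take $\kappa\le1$, and we take $P$, $P'$, and $I$ to be independent. For every $\lambda>0$, the hypothesis gives
\begin{equation}\label{eq:tails}
\E\,|P\cap\{w>\lambda\}|\le\kappa\lambda^{-1/7}
\qquad\text{and}\qquad
\E\,|I\cap\{w>\lambda\}|\le\lambda^{-8/7}.
\end{equation}
Let $P_\lambda=P\cap\{w\le\lambda\}$, and let $T(\lambda)$ be the probability that $P_\lambda$ touches $P'_\lambda$.

\begin{claim}\label{cl:rec}
For $\lambda\le1/2$, we have $T(\lambda)\le T(\lambda/2)+24d\lambda^{4/7}+60d\lambda^{-1/7}\sqrt{T(\lambda^3)}$.
\end{claim}
\begin{proof}
Let $A=\{u\in I:\lambda/2<w_u\le\lambda\}$. By~\eqref{eq:tails}, $\E|A|\le3\lambda^{-8/7}$. Suppose that $P_\lambda$ touches $P'_\lambda$, while $P_{\lambda/2}$ does not touch $P'_{\lambda/2}$. Up to exchanging the two paths, $P'$ then contains a vertex $u\in N[P_\lambda]$ with $\lambda/2<w_u\le\lambda$. As $\Pr[u\in P']\le\lambda\Pr[u\in I]$ for such $u$, a union bound gives
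\begin{equation}\label{eq:diff}
T(\lambda)-T(\lambda/2)\le2\lambda\,\E\,|A\cap N[P_\lambda]|.
\end{equation}

Fix $A$. Partition $P_\lambda$ into \emph{pieces} of two types: the single vertices of $P_\lambda\setminus P_{\lambda^3}$, and the components of $G[P_{\lambda^3}]$. The latter are pairwise anticomplete induced paths, and they avoid $A$ since $\lambda^3\le\lambda/2$. We bound the contribution of the pieces to $|A\cap N[P_\lambda]|$ in three groups.

\emph{Pieces that are not rich.} These include the single vertices that lie in $A$. Each contributes at most $2d$. By~\eqref{eq:tails}, the expected number of pieces is at most $1+2\lambda^{-3/7}\le3\lambda^{-3/7}$. The expected contribution is thus at most $6d\lambda^{-3/7}$.

\emph{Rich pieces of the first type.} Let $I'$ be a fresh copy of $I$. A vertex $v$ with $w_v\le\lambda$ lies on $P$ with probability at most $\lambda\Pr[v\in I']$. The expected contribution is therefore at most
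\[\lambda\,\E\sum_{v\in I',\ v\text{ rich}}|N(v)\cap A|\le2d\lambda|A|,\]
by Lemma~\ref{lem:rich}.

\emph{Rich pieces of the second type.} Let $Y(P)$ be the sum of $|N(Q)\cap A|$ over these pieces $Q$, and let $\theta=\sqrt{T(\lambda^3)}$. If $\theta=0$, then $P_{\lambda^3}$ is almost surely empty, and $Y=0$. Assume that $\theta>0$. Call a value of $P$ \emph{good} if, given this value, $P_{\lambda^3}$ touches $P'_{\lambda^3}$ with probability at most $\theta$. By Markov's inequality, $P$ fails to be good with probability at most $\theta$. By Lemma~\ref{lem:rich}, we always have $Y\le2d|A|$. So the values that are not good contribute at most $2d\theta|A|$ to $\E Y$.

Now sample $r=\lfloor1/(2\theta)\rfloor+1$ independent copies of $P$. Keep a copy if it is good and its part in $\{w\le\lambda^3\}$ touches the corresponding part of no other copy. Given its value, a good copy is kept with probability at least $1-(r-1)\theta\ge1/2$. The pieces of the second type of all kept copies are pairwise anticomplete. Lemma~\ref{lem:rich} thus gives
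\[\frac r2\,\E\big[Y\cdot\mathbf 1_{P\text{ good}}\big]\le2d|A|.\]
Since $r\ge1/(2\theta)$, we conclude that $\E Y\le10d\theta|A|$.

Summing the three bounds and averaging over $A$, we get
\[\E\,|A\cap N[P_\lambda]|\le6d\lambda^{-3/7}+(2d\lambda+10d\theta)\cdot3\lambda^{-8/7}.\]
The claim follows from~\eqref{eq:diff}.
\end{proof}

Choose $\lambda_0\le1/2$ such that $(\lambda/2)^{1/2}+84d\lambda^{4/7}\le\lambda^{1/2}$ for all $\lambda\le\lambda_0$. We show that $T(\lambda)\le\lambda^{1/2}$ for every power of two $\lambda\le\lambda_0$, by induction on increasing $\lambda$. If $\lambda$ is smaller than every positive $w_v$, then $T(\lambda)=0$. In the inductive step, we have
\[\lambda^{-1/7}\sqrt{T(\lambda^3)}\le\lambda^{3/4-1/7}\le\lambda^{4/7},\]
and Claim~\ref{cl:rec} gives the desired bound.

Finally, fix a power of two $\lambda\le\lambda_0$ with $\lambda^{1/2}\le\delta/2$. By~\eqref{eq:tails}, the two paths touch with probability at most $T(\lambda)+2\kappa\lambda^{-1/7}$. This is at most $\delta$ if $\kappa$ is small enough.
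\end{proof}

We now dualize. For non-negative vertex lengths $\ell$, let $D_\ell(u,v)$ be the minimum of $\sum_{z\in P}\ell_z$ over all $u$--$v$ paths $P$, or $\infty$ if there is no such path. A finite minimum is attained by an induced path. For a probability distribution $\mu$ on $V(G)$, define
\[\mathrm{spread}_\mu(\ell)=\E\min\{1,D_\ell(u,v)\},\]
where $u$ and $v$ are drawn independently from $\mu$.

\begin{lemma}\label{lem:lengths}
There is a constant $\delta>0$ such that, given an $n$-vertex graph $G\in\G$ and a rational distribution $\mu$ on $V(G)$, one can compute in polynomial time lengths $\ell_v\in[1/n,1]$ with
\[\mathrm{spread}_\mu(\ell)\ge\delta\qquad\text{and}\qquad\alpha(\{\ell\ge\lambda\})=O(\lambda^{-8})\quad\text{for all }\lambda\in(0,1].\]
\end{lemma}
\begin{proof}
Let $H'$ be obtained from $H$ by subdividing each edge twice. Let $h=|E(H')|$ and $\delta=1/(2h^2)$. Let $\kappa$ be given by Lemma~\ref{lem:touch} for this $\delta$, and let $K$ be an integer with $2(2/K)^{1/7}\le\kappa$.

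\begin{claim}\label{cl:exist}
There is $\ell^*\in[0,1]^{V(G)}$ with $\mathrm{spread}_\mu(\ell^*)\ge\delta$ and $\sum_{v\in I}(\ell^*_v)^8\le K$ for every independent set $I$.
\end{claim}
\begin{proof}
A \emph{routing} assigns to every ordered pair $(u,v)$ either an induced $u$--$v$ path or the empty path. The cost of a pair is the sum of the lengths of the vertices of its path, or $1$ if that path is empty.

Consider the following game. A maximizer picks $\ell\in[0,\infty)^{V(G)}$. A minimizer picks a probability distribution on pairs consisting of a routing and an independent set $I$. The payoff is the expected cost of a $\mu$-random pair of vertices, minus $\frac1K\E\sum_{v\in I}\ell_v^8$. It is continuous, concave in $\ell$, and linear in the minimizer's strategy, which ranges over a simplex. Sion's minimax theorem~\cite{Sion} therefore applies.

If the value of the game exceeds $\delta$, then some $\ell$ satisfies
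\[\mathrm{spread}_\mu(\ell)-\frac1K\max_I\sum_{v\in I}\ell_v^8>\delta.\]
The spread is at most $1$, and is unchanged when lengths are truncated at $1$. So the truncation of $\ell$ is as required.

Otherwise, fix an optimal strategy of the minimizer, and let $P$ be the random path it assigns to a $\mu$-random pair. Write $f_v=\Pr[v\in P]$ and $x_v=\Pr[v\in I]$. For every $\ell\ge0$,
\[\Pr[P=\emptyset]+\sum_v\big(f_v\ell_v-x_v\ell_v^8/K\big)\le\delta.\]
Taking $\ell=0$ shows that $\Pr[P=\emptyset]\le\delta$. Also, $x_v=0$ implies $f_v=0$, so we can write $f_v=w_vx_v$. Taking $\ell_v=(Kw_v/2)^{1/7}$ gives $\sum_vx_vw_v^{8/7}\le2(2/K)^{1/7}\le\kappa$. By Lemma~\ref{lem:touch}, two independent copies of $P$ touch with probability at most $\delta$.

Map the vertices of $H'$ to independent $\mu$-random vertices of $G$. For each edge of $H'$, join the images of its ends using an independently sampled routing. Each of these $h$ paths is distributed as $P$, and the paths of two disjoint edges are independent. Since $h\delta+\binom h2\delta<1$, there is an outcome in which no path is empty and the paths of any two disjoint edges are anticomplete.

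For $a\in V(H)$, let $B_a$ be the union of the paths of the edges of $H'$ incident to $a$. These sets are connected and pairwise anticomplete. For $ab\in E(H)$, the path of the middle edge of the subdivision of $ab$ meets $B_a$ and $B_b$. It is anticomplete to every other set $B_c$ and to every other middle path. Add to $B_a$ the interior of a minimal subpath of it from $B_a$ to $B_b$. Doing so once for each edge of $H$ exhibits $H$ as an induced minor of $G$, a contradiction.
\end{proof}

To compute suitable lengths, let $\mathcal K$ be the set of all $\ell\in[0,2]^{V(G)}$ such that $\mathrm{spread}_\mu(\ell)\ge\delta$ and $\sum_{v\in I}\ell_v^8\le K':=2^7(K+1)$ for every independent set $I$. This set is convex, and it contains the cube $\ell^*+[0,1/n]^{V(G)}$. We run the ellipsoid method~\cite{GLS} with the following oracle.
\begin{itemize}
\item If $\ell$ is outside $[0,2]^{V(G)}$, return a violated bound.
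\item If $\mathrm{spread}_\mu(\ell)<\delta$, compute a cheapest routing by shortest paths. Its expected cost is an affine function of the lengths, which separates $\ell$ from $\mathcal K$.
\item Otherwise, for each positive value $\lambda$ taken by $\ell$, apply Lemma~\ref{lem:local} to $G[\{\ell\ge\lambda\}]$. If it returns a set $J$ with $|J|\lambda^8>K'$, the convex constraint of $J$ is violated, and its gradient separates $\ell$ from $\mathcal K$.
\item If none of these applies, accept $\ell$.
\end{itemize}
As $\mathcal K$ contains a cube of side $1/n$, some point $\ell$ is accepted within polynomial time. It satisfies $\alpha(\{\ell\ge\lambda\})\le c_0K'\lambda^{-8}$ for all $\lambda>0$. Finally, replace $\ell_v$ by $\min\{1,\max\{\ell_v,1/n\}\}$. This does not decrease the spread. For $\lambda\le1/n$, the required bound follows from $n\le1/\lambda$.
\end{proof}

The usual rounding of such lengths loses a factor $\log n$. Since long vertices have small independence number, we can arrange to lose only $\log(2/\ell_v)$ at each vertex $v$.

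\begin{proposition}\label{prop:sep}
There is a constant $\beta\in(0,1)$ with the following property. Given an $n$-vertex graph $G\in\G$, a rational distribution $\mu$ on $V(G)$, and a set $Z\subseteq V(G)$, one can compute numbers $p_v\in(0,1]$ and sample a set $S\subseteq V(G)$, in expected time $n^{\alpha(Z)}$ times a polynomial in the input size, such that:
\begin{enumerate}
\item $\Pr[v\in S]\le p_v$ for every $v$, and $\alpha(\{p\ge\lambda\})=O(\lambda^{-9})$ for all $\lambda\in(0,1]$;
\item every component $C$ of $G-S$ satisfies $\mu(C)\le1-\beta$;
\item $\E\,\alpha(S\cap Z)=O(\alpha(Z)^{0.95})$.
\end{enumerate}
The numbers $p_v$ do not depend on the random choices.
\end{proposition}
\begin{proof}
Compute $k=\max\{1,\alpha(Z)\}$ by brute force. Take $\ell$ and $\delta$ from Lemma~\ref{lem:lengths}, and raise to $1/k$ all smaller lengths in $Z$. Both conclusions of that lemma still hold, since $\alpha(Z)\le1/\lambda$ whenever $\lambda\le1/k$.

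Set $\Delta=\delta/6$ and $G'=G-\{\ell>\Delta/8\}$. If $G'$ is empty, take $S=V(G)$; the bounds below then hold trivially. Give each edge $uv$ of $G'$ the length $\max\{\ell_u,\ell_v\}$, and let $B(v,\rho)$ denote the closed balls of the resulting metric.

For $0\le i\le\lceil\log_2n\rceil$, choose a maximal independent set of $G'[\{\ell\ge2^{-i}\}]$, and give each of its vertices mass $2^{-9i}$. The total mass is $O(\sum_i2^{-i})=O(1)$. Normalize it to a distribution $\pi$, and call the vertices in its support \emph{centers}. Each $v\in V(G')$ is equal or adjacent to a vertex of the set chosen for $i=\lceil\log_2(1/\ell_v)\rceil$. Hence
\begin{equation}\label{eq:mass}
\pi(B(v,\Delta/8))=\Omega(\ell_v^9).
\end{equation}

Pick $r$ uniformly in $[\Delta/2,\Delta]$. Order the centers by sampling from $\pi$ without replacement. Assign each vertex of $G'$ to the first center within distance $r$ of it. This partitions $V(G')$ into \emph{clusters}. Only the position of $r$ among the pairwise distances matters, so the partition can be sampled in expected polynomial time.

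\begin{claim}\label{cl:split}
For $v\in V(G')$ and $\rho\le\Delta/8$, the ball $B(v,\rho)$ meets more than one cluster with probability $O(\rho\log(2/\ell_v))$.
\end{claim}
\begin{proof}
Let $g(y)=\ln\pi(B(v,y))$. If the first center in $B(v,r+\rho)$ lies in $B(v,r-\rho)$, it receives all of $B(v,\rho)$. Given $r$, this fails with probability
\[1-e^{g(r-\rho)-g(r+\rho)}\le g(r+\rho)-g(r-\rho).\]
As $g$ is non-decreasing and non-positive, the average of the right-hand side over $r$ is
\[\frac2\Delta\Big(\int_{\Delta-\rho}^{\Delta+\rho}g-\int_{\Delta/2-\rho}^{\Delta/2+\rho}g\Big)\le-\frac{4\rho}\Delta\,g(\Delta/8).\]
We conclude by~\eqref{eq:mass}.
\end{proof}

Let $S$ consist of all vertices outside $G'$, and all $v\in V(G')$ that have a neighbor $u\in V(G')$ in another cluster with $\ell_u\le\ell_v$.

If $v\in S\cap V(G')$, then $B(v,\ell_v)$ meets two clusters. By Claim~\ref{cl:split}, there is thus a constant $c$ such that $\Pr[v\in S]\le p_v:=\min\{1,c\,\ell_v^{8/9}\}$. For $c$ large enough this also holds outside $G'$. The bound on $\alpha(\{\ell\ge\lambda\})$ now gives the first item.

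Every component of $G-S$ lies within a cluster. Any two of its vertices $u,v$ are therefore at distance at most $2\Delta$, which gives $D_\ell(u,v)\le2\Delta+\ell_u\le\delta/2$. If a component had measure greater than $1-\delta/4$, the spread would be less than $\delta/2+\delta/2$. So the second item holds with $\beta=\delta/4$.

For the third item, let $\rho=k^{-1/16}$. We may assume that $2\rho\le\Delta/8$, since otherwise $k$ is bounded by a constant. Let $Z_0=Z\cap\{\ell\le\rho\}$. Then $\alpha(Z\setminus Z_0)=O(\sqrt k)$.

Fix a maximum independent set $J$ of $G[Z_0]$. For any independent set $J'\subseteq S\cap Z_0$, the set $(J\setminus N[J'])\cup J'$ is independent, so $|J'|\le|J\cap N[J']|$. Moreover, for every $j\in J\cap N[S\cap Z_0]$, the ball $B(j,2\rho)$ meets two clusters. Thus $\alpha(S\cap Z_0)$ is at most the number of $j\in J$ for which this happens. Since $\ell_j\ge1/k$, Claim~\ref{cl:split} gives
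\[\E\,\alpha(S\cap Z)=O\big(\sqrt k+k^{15/16}\log(2k)\big)=O(k^{0.95}).\qedhere\]
\end{proof}

\section{Approximation scheme in graphs with no large constellation}\label{sec:scheme}

We now apply Proposition~\ref{prop:sep} recursively.

\begin{repfragile}
Given $\eps\in(0,1)$ and an $n$-vertex graph $G\in\G$, one can sample, in expected time $n^{O(\eps^{-10})}$, a set $X$ and a tree-decomposition of $G-X$ with independence number $O(\eps^{-10})$, such that $\Pr[v\in X]\le\eps$ for every vertex $v$.
\end{repfragile}
\begin{proof}
Fix a rational constant $b>1$ such that $\sigma:=b^{10}$ satisfies
\[\sigma\le2\qquad\text{and}\qquad\theta:=\sigma\Big(1-\frac\beta{2c_0}\Big)<1.\]
Let $\Sigma=\sum_{a\ge0}\sigma^{-a}$. Let $a_0$ be the least non-negative integer with $2b^{-a_0}/(b-1)\le\eps$. Note that $b^{a_0}=O(1/\eps)$.

\medskip
\noindent\emph{The recursion.}
Each node of the recursion tree holds a set $U\subseteq V(G)$, and an integer \emph{clock} $a_v\ge a_0$ for each $v\in U$. A vertex is \emph{protected} if its clock equals $a_0$. We write $U_a=\{v\in U:a_v\le a\}$, and define the \emph{potential} of the node as
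\[\Phi=\sum_{a\ge a_0}\sigma^{-a}\alpha(U_a).\]
At the root, $U=V(G)$, and every clock equals the least integer $a_1\ge a_0$ with $\sigma^{a_1}\ge n$. The root thus has potential at most $\Sigma$. Initially $X$ is empty.

If all vertices of $U$ are protected, the node is a leaf, with bag $U$. Otherwise we proceed as follows.
\begin{enumerate}
\item For each $a\ge a_0$, use Lemma~\ref{lem:local} to find an independent set $J_a\subseteq U_a$ of size at least $\alpha(U_a)/c_0$. Use the same set for all $a\ge a_1$. For $W\subseteq U$, let
\[m(W)=\sum_{a\ge a_0}\sigma^{-a}|J_a\cap W|.\]
Set $M=m(U)$, so that $\Phi/c_0\le M\le\Phi$.
\item Apply Proposition~\ref{prop:sep} to $G[U]$, with $\mu=m/M$ and $Z=U_{a_0+1}$, to obtain the numbers $p_v$.
\item Define new clocks by
\[a'_v=\max\big\{a_0,\ \min\{a_v-1,\ \lfloor\log_b(1/p_v)\rfloor\}\big\}.\]
The bag of the node is $B=\{v\in U:a'_v=a_0\}$.
\item Sample the set $S$ of Proposition~\ref{prop:sep} repeatedly, until
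\begin{equation}\label{eq:accept}
\mathrm{err}(S):=m(S)+\sum_{a\ge a_0}\sigma^{-a}\alpha(S\cap Z)\ \le\ \frac\beta2M+2c_1,
\end{equation}
where $c_1$ is the constant of Claim~\ref{cl:accept} below.
\item Add $S\setminus B$ to $X$. For each component $C$ of $G[U]-S$, create a child holding the set $C\cup(S\cap B)$, with the clocks $a'_v$.
\end{enumerate}

\begin{claim}\label{cl:accept}
There is a constant $c_1$ such that each trial in Step~4 succeeds with probability at least $1/2$.
\end{claim}
\begin{proof}
Let $\tau\in(0,1)$. For an independent set $J$, we have $\E|S\cap J|\le\tau|J|+\alpha(\{p\ge\tau\})$. By Items~1 and~3 of Proposition~\ref{prop:sep}, there is therefore a constant $c_\tau$ such that
\[\E|S\cap J_a|\le\tau|J_a|+c_\tau\qquad\text{and}\qquad\E\,\alpha(S\cap Z)\le\tau\alpha(Z)+c_\tau.\]
Moreover, $\sigma^{-a_0}\alpha(Z)\le\sigma\Phi\le2c_0M$. Hence
\[\E\,\mathrm{err}(S)\le\tau(1+2c_0\Sigma)M+2\Sigma c_\tau.\]
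Choose $\tau$ with $\tau(1+2c_0\Sigma)\le\beta/4$, set $c_1=2\Sigma c_\tau$, and apply Markov's inequality.
\end{proof}

\begin{claim}\label{cl:potential}
The potential of every node is $O(1)$.
\end{claim}
\begin{proof}
Consider a node with potential $\Phi$, and its child $W=C\cup(S\cap B)$ with potential $\Phi'$. If $a'_v\le a$, then $a_v\le a+1$ or $p_v>b^{-a-1}$. In particular, every vertex of $B$ lies in $Z$ or has $p_v>b^{-a_0-1}$. So for all $a\ge a_0$,
\begin{equation}\label{eq:levels}
\{v\in W:a'_v\le a\}\ \subseteq\ (C\cap U_{a+1})\ \cup\ (S\cap Z)\ \cup\ \{p>b^{-a-1}\}.
\end{equation}

The set $J_a\setminus(C\cup S)$ is independent, lies in $U_a$, and is anticomplete to $C$. Therefore
\[\alpha(C\cap U_a)\le\alpha(U_a)-|J_a\setminus(C\cup S)|.\]
Since $m(C)\le(1-\beta)M$, summing over $a$ gives
\[\sum_{a\ge a_0}\sigma^{-a}\alpha(C\cap U_a)\le\Phi-\big(M-m(C)-m(S)\big)\le\Phi-\beta M+m(S).\]
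The last set in~\eqref{eq:levels} has independence number $O(b^{9a})$, and $\sum_a\sigma^{-a}b^{9a}=\sum_ab^{-a}=O(1)$. Combining these bounds with~\eqref{eq:accept} and $M\ge\Phi/c_0$, we obtain
\[\Phi'\le\sigma\big(\Phi-\beta M+\mathrm{err}(S)\big)+O(1)\le\theta\Phi+c_2\]
for some constant $c_2$. By induction, every potential is at most $\max\{\Sigma,\ c_2/(1-\theta)\}$.
\end{proof}

\noindent\emph{The bags.}
By Claim~\ref{cl:potential}, $\alpha(U_{a_0+1})=O(\sigma^{a_0})=O(\eps^{-10})$ at every node. The bag of a leaf is contained in $U_{a_0+1}$. Any other bag is contained in $U_{a_0+1}\cup\{p>b^{-a_0-1}\}$. So all bags have independence number $O(\eps^{-10})$.

\medskip
\noindent\emph{The running time.}
Every clock above $a_0$ decreases from a node to its children, so the tree has depth at most $a_1-a_0=O(\log n)$. A vertex outside $B$ is passed to at most one child. At any given depth, the sets of unprotected vertices are thus pairwise disjoint, and at most $n$ nodes have children. Each node has at most $n$ children, so the tree has polynomial size. The work at a node is polynomial, except for computing independence numbers of subsets of $Z$. These take time $n^{O(\eps^{-10})}$ by brute force.

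\medskip
\noindent\emph{The tree-decomposition.}
Follow a vertex $v$ down from the root. As long as it is not in a bag, it is either added to $X$ or passed to exactly one child. Once it is in a bag, it is never added to $X$, and it belongs to the bag of every descendant whose set contains it. Hence the vertices of $X$ lie in no bag, and the bags containing any other vertex form a non-empty subtree.

Let $uv$ be an edge of $G-X$, and take a deepest node whose set contains both $u$ and $v$. If it is a leaf, its bag contains both. Otherwise, neither vertex lies in $S\setminus B$. If one of them were in a component $C$ of $G[U]-S$, then both would be in the child $C\cup(S\cap B)$. So both lie in $S\cap B\subseteq B$.

\medskip
\noindent\emph{The deletion probability.}
Fix a vertex $v$. It can be added to $X$ only at a node where $v\in U\setminus B$. These nodes lie on a single path from the root. Along this path, the values $a'_v$ strictly decrease and remain above $a_0$.

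At such a node, $a'_v$ is determined before $S$ is sampled, and $p_v\le b^{-a'_v}$. By Claim~\ref{cl:accept}, conditioning on~\eqref{eq:accept} at most doubles any probability. Given everything that happened before, $v$ is therefore added to $X$ at this node with probability at most $2b^{-a'_v}$. In every execution, these bounds sum to at most
\[2\sum_{a>a_0}b^{-a}=\frac{2b^{-a_0}}{b-1}\le\eps.\]
Taking expectations gives $\Pr[v\in X]\le\eps$.
\end{proof}

The approximation scheme follows. We prove it for all of $\G$, which covers the case $H=K_{t,t}$ and $s=t$ stated in the introduction.

\begin{repscheme}
Given $\eps\in(0,1)$ and a weighted $n$-vertex graph $G\in\G$, one can find, in expected time $n^{O(\eps^{-10})}$ and with probability at least $1/2$, an independent set of weight at least $1-\eps$ times the optimum.
\end{repscheme}
\begin{proof}
Apply Theorem~\ref{thm:fragile} with $\eps/2$, and solve MWIS exactly in $G-X$ using the tree-decomposition. Let $I^*$ be an optimal solution in $G$. The expected weight of $I^*\cap X$ is at most $\eps/2$ times that of $I^*$. By Markov's inequality, with probability at least $1/2$, the independent set $I^*\setminus X$ of $G-X$ retains a $1-\eps$ fraction of the optimum.
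\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
If an induced-minor-closed class misses some complete bipartite graph, it is contained in $\G(K_{t,t},t)$ for some $t$, and Theorem~\ref{thm:fragile} applies.

Conversely, consider a random vertex set $X$ of $K_{2r,2r}$ containing each vertex with probability at most $1/4$. Some outcome has $|X|\le r$, and leaves an induced $K_{r,r}$. This graph has tree-independence number $r$~\cite{DMS2}, and $r$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:meta}]
Apply Theorem~\ref{thm:fragile} with $\eps/2$, and let $k$ be the resulting bound on the independence number of the bags. By Ramsey's theorem, every induced subgraph of $G-X$ that lies in $\Pi$ has boundedly many vertices in each bag. Its treewidth is thus at most a constant $r$, depending on $k$ and $\Pi$.

For fixed $k$, $r$, and a fixed $\mathrm{CMSO}_2$ formula, a heaviest induced subgraph of treewidth at most $r$ satisfying the formula can be found in polynomial time, given a tree-decomposition with independence number at most $k$~\cite{LPR}. We can therefore solve the problem exactly in $G-X$. Since $\Pi$ is hereditary, an optimal solution in $G$ remains feasible after removing $X$. We conclude as for Theorem~\ref{thm:scheme}.
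\end{proof}

\section{Conclusion}

We characterized the induced-minor-closed classes that are fractionally tree-$\alpha$-fragile, and obtained a randomized PTAS for MWIS in each of them. We did not try to optimize the exponent $10$, or to derandomize the algorithm. On $\G(H,s)$ in general, the degree of the polynomial must depend on $\eps$ unless $\mathrm{FPT}=\mathrm W[1]$, because of unit disk graphs~\cite{Marx}.

Question~\ref{q:ptas} remains open for classes that contain all complete bipartite graphs, such as string graphs or graphs excluding a large grid as an induced minor. By Corollary~\ref{cor:dichotomy}, a scheme for those classes cannot come from fractional tree-$\alpha$-fragility. A natural intermediate case is that of $H$-induced-minor-free graphs with no $K_{t,t}$ as an induced \emph{subgraph}. It includes intersection graphs of pseudo-disks. These graphs may contain large constellations, which our proof of Lemma~\ref{lem:touch} cannot accommodate. By Theorem~\ref{thm:fragile}, it would be enough to destroy all large constellations by deleting an efficiently sampled set that contains each vertex with small probability.

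\end{document}
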